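\documentclass[11pt,a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,longtable}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
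\renewcommand{\epsilon}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{Band edge localization in high-contrast media\\ with sharp interfaces and arbitrarily distributed radii}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider divergence-form operators in $\R^d$, $d\ge2$, describing a stiff matrix with soft spherical inclusions whose radii are independent and identically distributed. Capoferri and T\"aufer proved Anderson localization near band edges when the inclusions are smoothed by a boundary layer and the radii have a bounded density which is sufficiently thin near the end of its support. We remove all three hypotheses: the interfaces may be sharp, and the law of the radii may be any non-degenerate one, Bernoulli laws included. We obtain Anderson and strong dynamical localization at both edges of every spectral gap which stays open when the holes in the support of the law, if there are any, are filled in. The proof rests on a large-scale unique continuation estimate across many interfaces, a Lifshitz-type bound which allows degenerate Floquet edges, and a Wegner estimate for singular laws.

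\medskip
\noindent{\bf 2020 MSC classes:} Primary 47B80, 82B44. Secondary 35B60, 35R60, 74A40.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

In this paper we show that a high-contrast composite with spherical inclusions localizes waves near band edges as soon as the radii of the inclusions are not deterministic.

High-contrast composites are modelled by operators $-\operatorname{div}a\nabla$, where $a$ is of order one in a connected matrix and small in the inclusions. Resonances of the inclusions open gaps in the spectrum. This was shown by Zhikov~\cite{Zh} for periodic media and by Cherdantsev, Cherednichenko and Vel\v{c}i\'c~\cite{CCV} for random ones. Next to these gaps one expects \emph{Anderson localization}, that is, pure point spectrum with exponentially decaying eigenfunctions. For coefficients depending linearly on random variables with a density, results of this kind go back to Figotin and Klein~\cite{FK} and to Stollmann~\cite{St}.

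The work closest to ours is that of Capoferri and T\"aufer~\cite{CT}, who introduced the localization problem for random radii and solved it under three restrictions.
\begin{enumerate}[(i)]
\item The coefficient is Lipschitz continuous, each inclusion being surrounded by a boundary layer.
\item The law $\mu$ of the radii is thin near the top $\omega_+$ of its support: $\mu([\omega_+-s,\omega_+])\le s^\kappa$ for small $s$, with a large, inexplicit $\kappa$. This excludes the uniform distribution.
\item The law $\mu$ has a bounded density.
\end{enumerate}
We dispense with all three. Let us describe what each of them involves, and on which earlier ideas we draw.

\medskip

Restriction (i) comes from the unique continuation estimates of Dicke and Veseli\'c~\cite{DV}. Across a single interface, Carleman estimates are available thanks to Le Rousseau and Robbiano~\cite{LR}, see also~\cite{LL,DFLVW}. They use weights whose normal derivative jumps at the interface. Chaining the resulting local inequalities over a distance $R$ gives lower bounds of size $\exp(-e^{CR})$, which is too weak for us. We show that, for our scalar coefficients, an arbitrarily small jump suffices, even where the gradient of the weight is tangent to the interface, and that the cost is polynomial. One weight can then cross all interfaces at once. This gives bounds of size $\exp(-R^K)$.

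Restriction (ii) serves to prove an initial scale estimate. For Schr\"odinger operators it can be avoided through internal Lifshitz tails, established by Klopp~\cite{Kl} at non-degenerate Floquet edges and by Klopp and Wolff~\cite{KW} in dimension two; see Najar~\cite{Na} for acoustic operators. It can also be avoided by the method of Seelmann and T\"aufer~\cite{ST}, which needs unique continuation with an exponent $K<d$. We know neither non-degeneracy nor $K<d$. Instead, we exclude flat bands by a reflection argument in the spirit of Friedlander~\cite{Fr}. It follows that no single inclusion has much effect on the Bloch waves near the edge, and the matrix Chernoff inequality~\cite{Tr} then applies.

Restriction (iii) serves to prove a Wegner estimate. Bourgain and Kenig~\cite{BK} treated Bernoulli \emph{potentials} in $\R^d$ by means of free sites and Sperner's lemma, and Germinet and Klein~\cite{GK} extended their result to general laws. The lattice problem was solved by Ding and Smart~\cite{DS} for $d=2$, by Li and Zhang~\cite{LZ} for $d=3$, and recently by Li, Liu and Zhang~\cite{LLZ} in all dimensions. The scheme common to these works requires an exponent $K<(1+\sqrt3)/2$, see~\cite[Section~1.2]{LLZ}. We keep the free sites, but replace Sperner's lemma with an argument that works for \emph{every} $K$. The free sites are revealed in shells around the resonant region, and each shell removes a resonance with probability at least $1/2$. Revealing discrete disorder step by step in order to break resonances is an idea found in Imbrie's work on lattice models at large disorder~\cite{Im}. A related martingale argument was used by Liu, Shi and Zhang~\cite{LSZ} for a hierarchical model. We are not aware of an earlier proof of localization in $\R^d$, $d\ge2$, with Bernoulli disorder in the principal part of the operator.

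\subsection*{Structure of the paper}
\addcontentsline{toc}{subsection}{Structure of the paper}

The model is defined in Section~\ref{sec:problem}, and Section~\ref{sec:results} contains our results together with their limitations. Section~\ref{sec:gaps} identifies the band edges. Sections~\ref{sec:ucp}, \ref{sec:ise} and~\ref{sec:wegner} deal with unique continuation, the initial scale estimate and the Wegner estimate, in this order. Section~\ref{sec:msa} closes the induction on scales and derives localization.

\subsection*{List of notation}
\addcontentsline{toc}{subsection}{List of notation}
\begin{longtable}{ll}
\hline
\textbf{Symbol} & \textbf{Description}\\
\hline\hline
$b_r$, $a_\omega$ & Single-site profile and diffusion coefficient~\eqref{eq:coef}\\
$\cA_\omega$, $\cA_{\omega,\Lambda}$ & The operator and its Dirichlet restriction to $\Lambda$\\
$B_R(x)$ & Open Euclidean ball\\
$\be$ & The constant sequence $(1)_{z\in\Z^d}$\\
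$h$ & Thickness of the boundary layer, possibly zero\\
$\lambda_n(\cdot)$ & $n$-th eigenvalue, counted with multiplicity\\
$Q_j(x)$ & Cube formed by the sites within distance $j$ of $x$\\
$r_0$ & The constant $(\omega_+-\omega_-)/6$\\
$\cS$ & Set of discontinuities of $a_\omega$\\
$\Sigma$, $\Sigma^*$ & Almost sure spectrum and the set~\eqref{eq:sigmastar}\\
$\square_z$, $\chi_z$ & Unit cell centred at $z$ and its indicator function\\
$\|\cdot\|$, $\|\cdot\|_U$ & $L^2$-norm or operator norm; norm of $L^2(U)$\\
\hline
\end{longtable}

\section{Statement of the problem}
\label{sec:problem}

Fix $d\ge2$, $\epsilon\in(0,1)$, $h\ge0$ and a Borel probability measure $\mu$ on $\R$ such that
\begin{equation}\label{eq:mu}
0<\omega_-:=\min\supp\mu<\omega_+:=\max\supp\mu<\tfrac12-h .
\end{equation}
Nothing else will be assumed about $\mu$. Let $\omega=(\omega_z)_{z\in\Z^d}$ be independent random variables with law $\mu$. Put $\square_z:=z+[-\frac12,\frac12)^d$ and
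\begin{equation}\label{eq:coef}
b_r(y):=\begin{cases}
\epsilon^2 & |y|\le r,\\
\epsilon^2+(1-\epsilon^2)(|y|-r)/h & r<|y|\le r+h,\\
1 & |y|>r+h,
\end{cases}
\qquad a_\omega(x):=b_{\omega_z}(x-z)\quad(x\in\square_z).
\end{equation}
Let $\cA_\omega=-\operatorname{div}a_\omega\nabla$ be the self-adjoint operator in $L^2(\R^d)$ with form domain $H^1(\R^d)$. By ergodicity its spectrum almost surely equals a deterministic set $\Sigma$.

\begin{remark}
We have scaled the period to one. For $h=\epsilon^{\gamma-1}/4$, the operator $\epsilon^{-2}\cA_\omega$ is unitarily equivalent to the operator $\cA^\epsilon_\omega$ of~\cite{CT}. For $h=0$ it is equivalent to the two-phase operator denoted there by $\hat\cA^\epsilon_\omega$.
\end{remark}

The jump set $\cS$ of $a_\omega$ is the union of the spheres $\partial B_{\omega_z}(z)$ if $h=0$, and is empty if $h>0$. The profile $b_r$ is non-increasing in $r$. With $r_0:=(\omega_+-\omega_-)/6$ we have
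\begin{equation}\label{eq:ball}
r-r'\ge3r_0\quad\Longrightarrow\quad b_{r'}-b_r\ge c>0\ \text{ on a ball of radius $r_0$ in }\{r'+r_0<|y|<r\}.
\end{equation}

Points of $\Z^d$ are called \emph{sites}, and distances between sites are measured in the maximum norm. A \emph{cube} of side $L\in\N$ is an open cube made up of $L^d$ cells. We identify a set of sites with the corresponding union of cells. The Dirichlet restriction of $\cA_\omega$ to a cube $\Lambda$ is denoted by $\cA_{\omega,\Lambda}$. Reflection in a face of a cell preserves the class of coefficients~\eqref{eq:coef}. Hence, by repeated \emph{odd reflection}, a solution $u\in H^1_0(\Lambda)$ of $(\cA_\omega-E)u=f$ extends to a $2L$-periodic solution of an equation of the same type in $\R^d$.

The band edges we study are the positive boundary points of
\begin{equation}\label{eq:sigmastar}
\Sigma^*:=\bigcup_{r\in[\omega_-,\omega_+]}\sigma(\cA_{r\be}).
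\end{equation}
By Lemma~\ref{lem:gaps} below, each of them is an edge of a gap of $\Sigma$. If $\supp\mu$ is an interval, then $\Sigma=\Sigma^*$, so that \emph{every} gap edge is of this kind. The set $\Sigma^*$ depends on $\mu$ only through $\omega_\pm$. It has gaps when $\epsilon$ and $\omega_+-\omega_-$ are small and $\omega_+<1/4$: see~\cite[\S5.6.4]{CCV} for $h=0$ and~\cite[Section~4]{CT} for $h=\epsilon^{\gamma-1}/4$, $\gamma\ge2$.

From now on $E_0>0$ is a fixed boundary point of $\Sigma^*$, either a lower or an upper band edge. Constants $c,C>0$ may change from line to line and depend only on $d,\epsilon,h,\mu,E_0$.

\section{Main results}
\label{sec:results}

All statements are made under the sole assumption~\eqref{eq:mu}.

\begin{theorem}[Anderson localization]\label{thm:AL}
Let $E_0>0$ be a boundary point of $\Sigma^*$. There exist $m>0$ and an interval $I_0$ with $E_0$ in its interior such that, almost surely, the spectrum of $\cA_\omega$ in $I_0$ is pure point and every eigenfunction $\psi$ with eigenvalue in $I_0$ satisfies $\|\chi_y\psi\|\le C_\psi e^{-m|y|}$ for all $y\in\Z^d$.
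\end{theorem}

\begin{theorem}[Strong dynamical localization]\label{thm:DL}
For the same interval $I_0$ there exists $\zeta>0$ such that
\[
\E\Big[\sup_{\|f\|_\infty\le1}\big\|\chi_x\,\mathbf 1_{I_0}(\cA_\omega)f(\cA_\omega)\,\chi_y\big\|_{\mathrm{HS}}^2\Big]\le Ce^{-|x-y|^\zeta}\qquad(x,y\in\Z^d),
\]
where $f$ ranges over Borel functions. In particular, for all $n\in\N$ and all compactly supported $\psi\in L^2(\R^d)$,
\begin{equation}\label{eq:moments}
\E\Big[\sup_{t\in\R}\big\||\cdot|^n e^{-it\cA_\omega}\mathbf 1_{I_0}(\cA_\omega)\psi\big\|^2\Big]<\infty .
\end{equation}
\end{theorem}

The proofs are based on the next three results. The first one is deterministic.

\begin{theorem}[Quantitative unique continuation]\label{thm:UCP}
There exists $K\in\N$ with the following property. Let $\omega\in[\omega_-,\omega_+]^{\Z^d}$, $E\in[E_0/2,2E_0]$, $R\ge2d$, and suppose $B_{r_0}(x_0)\cap\cS=\emptyset$. If $u\in H^1(B_{4R}(x_0))$ is a weak solution of $(\cA_\omega-E)u=f\in L^2(B_{4R}(x_0))$, then for all $s\ge1$
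\begin{equation}\label{eq:UCP}
\|u\|_{B_R(x_0)}\le e^{sR^K}\big(\|\nabla u\|_{B_{r_0}(x_0)}+\|f\|_{B_{4R}(x_0)}\big)+e^{-s}\|u\|_{B_{4R}(x_0)} .
\end{equation}
\end{theorem}

\begin{theorem}[Initial scale estimate]\label{thm:ISE}
There exist $\alpha\in(0,1]$ and $\delta_0>0$ such that the following holds for every cube $\Lambda$ of side $L$ and every $\delta\in[1/L,\delta_0]$. With probability at least $1-CL^d\exp(-c\delta^{-\alpha})$,
\[
\sigma(\cA_{\omega,\Lambda})\cap[E_0-c\delta,E_0+c\delta]=\emptyset ,
\]
and this remains true if the profile in any one cell is replaced by any measurable function between $b_{\omega_+}$ and $b_{\omega_-}$.
\end{theorem}

\begin{theorem}[Wegner estimate]\label{thm:W}
There exist $\zeta_0>0$, $\ell_0\in\N$ and an interval $I$ with $E_0$ in its interior such that, for all $E\in I$, all integers $L\ge\ell\ge\ell_0$ and all cubes $\Lambda$ of side $L$,
\[
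\PP\big[\dist(E,\sigma(\cA_{\omega,\Lambda}))\le e^{-\ell}\big]\le L^d\exp(-\ell^{\zeta_0}).
\]
\end{theorem}

\begin{remark}
Two limitations should be pointed out. First, if $\supp\mu$ is disconnected, then $\Sigma$ may have further gaps inside $\Sigma^*$. We prove nothing about their edges; a similar gap condition appears in~\cite[(H3$'$)]{ST}. Second, our exponent $\zeta$ is small, whereas~\cite{CT} reach every $\zeta<1$ under (i)--(iii).
\end{remark}

\section{Gaps in the spectrum of \texorpdfstring{$\cA_\omega$}{A}}
\label{sec:gaps}

Let $\lambda_n(r,k)$ be the Floquet eigenvalues of $\cA_{r\be}$, that is, the eigenvalues of the form $\int b_r|(\nabla+ik)u|^2$ on the unit torus. By the min-max principle they are non-increasing in $r$, their square roots are $1$-Lipschitz in $k$, and they tend to infinity with $n$, uniformly in $r$ and $k$.

\begin{lemma}\label{lem:gaps}
\begin{enumerate}[(a)]
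\item $\Sigma^*$ is a locally finite union of compact intervals. The minimum of each of its components lies in $\sigma(\cA_{\omega_+\be})$, and the maximum lies in $\sigma(\cA_{\omega_-\be})$.
\item For every cube $\Lambda$ and every $n$ we have $[\lambda_n(\cA_{\omega_+\be,\Lambda}),\lambda_n(\cA_{\omega_-\be,\Lambda})]\subset\Sigma^*$.
\item $\bigcup_{r\in\supp\mu}\sigma(\cA_{r\be})\subset\Sigma\subset\Sigma^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $a_j\to a$ almost everywhere, with $\epsilon^2\le a_j\le1$. The associated operators satisfy
\[
\|(\cA_j+1)^{-1}f-(\cA+1)^{-1}f\|_{H^1}\le C\|(a_j-a)\nabla(\cA+1)^{-1}f\|\to0 .
\]
On a cube with Dirichlet or quasi-periodic conditions, $(\cA+1)^{-1}\colon L^2\to H^1$ is compact, so the convergence is uniform in $\|f\|\le1$. Thus $\lambda_n(r,k)$ and $\lambda_n(\cA_{r\be,\Lambda})$ are continuous in $r$. As $\Sigma^*$ is the union of the ranges of the functions $\lambda_n(\cdot,\cdot)$, we get (a). By odd reflection, $\lambda_n(\cA_{r\be,\Lambda})$ is a Floquet eigenvalue of $\cA_{r\be}$, which gives (b).

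By (b) and monotonicity, $\sigma(\cA_{\omega,\Lambda})\subset\Sigma^*$. Since $\cA_{\omega,\Lambda}\to\cA_\omega$ in the strong resolvent sense as $\Lambda\uparrow\R^d$, we obtain $\Sigma\subset\Sigma^*$. Finally, if $r\in\supp\mu$, then almost surely some sequence of translates of $\omega$ converges pointwise to $r\be$. Strong resolvent convergence gives $\sigma(\cA_{r\be})\subset\Sigma$.
\end{proof}

\section{Quantitative unique continuation}
\label{sec:ucp}

In this section we prove Theorem~\ref{thm:UCP}. Derivatives are always taken away from the interface. We call a function \emph{admissible} if it has compact support, is $H^2$ up to the interface from either side, and both $u$ and $a\,\partial_nu$ are continuous across the interface.

We start with a flat interface. There one has an estimate of elliptic strength, provided the weight on the right has a slightly stronger kink than the weight on the left.

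\begin{lemma}\label{lem:flat}
Let $a$ equal a constant $a_\pm>0$ on $\{\pm y_d>0\}$. For all $\mathbf p\in\R^d$, $\beta>0$, $j\ge0$ and all admissible $u$,
\[
\beta^2\big\|e^{\mathbf p\cdot y+j\beta|y_d|}u\big\|\le C\big\|e^{\mathbf p\cdot y+(j+1)\beta|y_d|}\Delta u\big\| ,
\]
where $C$ depends only on $a_\pm$.
\end{lemma}

\begin{proof}
Write $\mathbf p=(p',p_d)$. By symmetry we may assume $p_d\ge0$. Take the Fourier transform of $e^{p'\cdot y'}u$ in $y'$, fix the frequency $k'$, and let $\varphi_\pm(t)$, $t>0$, be the value at $y_d=\pm t$. Choose $\varkappa\in\mathbb C$ with $\varkappa^2=(k'+ip')\cdot(k'+ip')$ and $\operatorname{Re}\varkappa\ge0$. The functions $\varphi_\pm$ have bounded support, and
\[
\varphi_+(0)=\varphi_-(0)=:\varphi_0,\qquad a_+\varphi_+'(0)+a_-\varphi_-'(0)=0 .
\]
Put $g_\pm:=\varphi_\pm''-\varkappa^2\varphi_\pm$ and $N:=\sum_\pm\|e^{(\pm p_d+(j+1)\beta)t}g_\pm\|$. By Plancherel's theorem it suffices to show that $\beta^2\|e^{(\pm p_d+j\beta)t}\varphi_\pm\|\le CN$.

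For $\lambda\in\{\varkappa,-\varkappa\}$, integration by parts gives
\[
\lambda\varphi_0-\varphi_\pm'(0)=\int_0^\infty e^{\lambda t}g_\pm\,dt .
\]
The modulus of this is at most $\beta^{-1/2}N$ whenever $\operatorname{Re}\lambda\le\pm p_d$. If $\operatorname{Re}\varkappa\le p_d$, we use both values of $\lambda$ on the side $+$. Otherwise we use $\lambda=-\varkappa$ on both sides. In either case the transmission conditions yield $|\varkappa\varphi_0|+|\varphi'_\pm(0)|\le C\beta^{-1/2}N$. If $|\varkappa|\le\beta/2$, we also use $\varphi_0=\int_0^\infty\varkappa^{-1}\sinh(\varkappa t)g_+\,dt$, where the kernel (equal to $t$ if $\varkappa=0$) is bounded by $te^{\beta t/2}$. Altogether,
\begin{equation}\label{eq:cauchy}
(|\varkappa|+\beta)|\varphi_0|+|\varphi_\pm'(0)|\le C\beta^{-1/2}N .
\end{equation}

Next, let $w\in H^1(0,\infty)$ have bounded support, and let $\lambda\in\mathbb C$, $s\in\R$. For every $s'\in\R$,
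\[
2\operatorname{Re}\int_0^\infty e^{2s't}(w'-\lambda w)\bar w\,dt=-|w(0)|^2-2(s'+\operatorname{Re}\lambda)\|e^{s't}w\|^2 .
\]
One of the choices $s'\in\{s,s+\beta/2\}$ satisfies $|s'+\operatorname{Re}\lambda|\ge\beta/4$. Hence
\[
\beta\|e^{st}w\|\le C\big(\beta^{1/2}|w(0)|+\|e^{(s+\beta/2)t}(w'-\lambda w)\|\big).
\]
Apply this first to $w=\varphi_\pm'+\varkappa\varphi_\pm$ with $\lambda=\varkappa$ and $s=\pm p_d+(j+\frac12)\beta$, and then to $w=\varphi_\pm$ with $\lambda=-\varkappa$ and $s=\pm p_d+j\beta$. Together with~\eqref{eq:cauchy}, this proves the claim.
\end{proof}

We return to $a_\omega$ and move $x_0$ to the origin. If $h=0$, the spheres forming $\cS$ are uniformly separated and have radii at least $\omega_-$. So there are $t_0>0$ and a function $\varrho$ which equals $\dist(\cdot,\cS)$ where this distance is at most $t_0$, is at least $t_0$ elsewhere, and is bounded together with its derivatives up to order four on $\R^d\setminus\cS$. All bounds are uniform in $\omega$. If $h>0$, we put $\varrho=0$. Define
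\[
\phi_j(x):=|x|^{-1}+j\kappa\varrho(x)\quad(j=0,1,2),\qquad\kappa:=c_1R^{-3}.
\]
The Hessian of $|x|^{-1}$ has the radial eigenvalue $2|x|^{-3}$ and the tangential eigenvalue $-|x|^{-3}$. We can therefore fix $c_1>0$ so small that, on $B_{4R}\setminus(\cS\cup\{0\})$,
\begin{equation}\label{eq:convex}
\phi_2''\ge-\tfrac54|x|^{-3},\quad
\phi_2''(\nabla\phi_2,\nabla\phi_2)\ge\tfrac74|x|^{-3}|\nabla\phi_2|^2,\quad
|\nabla\phi_2|\ge\tfrac12|x|^{-2},\quad 2\kappa\varrho\le\tfrac1{4R}.
\end{equation}
In this section $X\lesssim Y$ means $X\le R^CY$.

\begin{proposition}[Carleman estimate]\label{prop:carleman}
There exists $C_0$ such that, for $\tau\ge R^{C_0}$ and all admissible $u$ supported in $\{r_0/4<|x|<4R\}$,
\[
\sum_{i=0}^2\tau^{2-i}\|e^{\tau\phi_2}\nabla^iu\|\lesssim\tau^{1/2}\|e^{\tau\phi_2}\Delta u\| .
\]
\end{proposition}

\begin{proof}
We may take $u$ real. Put $N_j:=\sum_{i\le2}\tau^{2-i}\|e^{\tau\phi_j}\nabla^iu\|$ and $P:=\|e^{\tau\phi_2}\Delta u\|$, and note that $\phi_0\le\phi_1\le\phi_2$. On balls of radius $2/\tau$ the weights vary by a bounded factor. Rescaling the local $H^2$-estimate for transmission problems (see, e.g., \cite[Chapter~4]{Mc}) to such balls and summing, we obtain
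\begin{equation}\label{eq:ell}
N_j\le C\big(P+\tau^2\|e^{\tau\phi_j}u\|\big).
\end{equation}

\emph{Step 1: away from the interfaces.} Let $w$ be as $u$, with support disjoint from $\cS$. Write $\phi=\phi_2$ and $v=e^{\tau\phi}w$. Then $e^{\tau\phi}\Delta w=Sv+Tv$, where $S=\Delta+\tau^2|\nabla\phi|^2$ and $T=-\tau(2\nabla\phi\cdot\nabla+\Delta\phi)$. Integration by parts gives
\begin{align*}
2\langle Sv,Tv\rangle&=\int4\tau\phi''(\nabla v,\nabla v)+4\tau^3\phi''(\nabla\phi,\nabla\phi)v^2-\tau(\Delta^2\phi)v^2,\\
\int|x|^{-3}|\nabla v|^2&=\int\tau^2|x|^{-3}|\nabla\phi|^2v^2-|x|^{-3}vSv+\tfrac12(\Delta|x|^{-3})v^2 .
\end{align*}
With~\eqref{eq:convex} it follows that
\[
\|Sv+Tv\|^2\ge\|Sv\|^2+2\tau^3\int|x|^{-3}|\nabla\phi|^2v^2-C\tau\|v\|\|Sv\|-C\tau\|v\|^2\ge(cR^{-7}\tau^3-C\tau^2)\|v\|^2 .
\]
For large $C_0$ we conclude that
\begin{equation}\label{eq:free}
\tau^{3/2}\|e^{\tau\phi_2}w\|\lesssim\|e^{\tau\phi_2}\Delta w\| .
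\end{equation}
If $h>0$, then \eqref{eq:ell} and~\eqref{eq:free} finish the proof. From now on $h=0$.

\emph{Step 2: near the interfaces.} We claim that
\begin{equation}\label{eq:iter}
N_j\lesssim P+\tau^{-1/2}N_{j+1}\qquad(j=0,1).
\end{equation}
Let $U$ be the $\tau^{-1/2}$-neighbourhood of $\cS$. Choose cut-offs $\theta_i$ with $\sum_i\theta_i=1$ on $U$ and $|\nabla^l\theta_i|\le C\tau^{l/2}$, $l\le2$, whose supports have diameter $O(\tau^{-1/2})$ and bounded overlap. We take them constant in the normal direction near $\cS$, so that each $\theta_iu$ is admissible.

On the support of $\theta_i$ we use coordinates $y$, where $y_d$ is the signed distance to the sphere and $y'$ are geodesic normal coordinates on it. In these coordinates the transmission conditions are those of Lemma~\ref{lem:flat}. Moreover $|y|\le C\tau^{-1/2}$ and, if $\theta_iu\neq0$,
\[
\Delta=\Delta_y+O(|y|)\nabla_y^2+O(1)\nabla_y,\qquad\tau\phi_j=c_i+\mathbf p_i\cdot y+j\tau\kappa|y_d|+O(1),
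\]
with $c_i$ and $\mathbf p_i$ independent of $j$. In particular,
\[
|\Delta_y(\theta_iu)|\le C\big(|\Delta u|+\tau^{-1/2}|\nabla^2u|+\tau^{1/2}|\nabla u|+\tau|u|\big).
\]
We apply Lemma~\ref{lem:flat} with $\beta=\tau\kappa$ to each $\theta_iu$ and sum the squares. This gives
\[
\kappa^2\tau^2\|e^{\tau\phi_j}u\|_U\le C(P+\tau^{-1/2}N_{j+1}).
\]
Outside $U$ we have $e^{\tau(\phi_j-\phi_{j+1})}\le e^{-\kappa\sqrt\tau}\le\kappa^{-1}\tau^{-1/2}$. Now~\eqref{eq:iter} follows from~\eqref{eq:ell}. Using~\eqref{eq:iter} twice, we find $N_0\lesssim P+\tau^{-1}N_2$.

\emph{Step 3: conclusion.} Let $\vartheta$ vanish within distance $1/\tau$ of $\cS$ and equal $1$ beyond distance $2/\tau$, with $|\nabla^l\vartheta|\le C\tau^l$. Where $\vartheta\ne1$, the weights $e^{\tau\phi_0}$ and $e^{\tau\phi_2}$ are comparable. Hence $\|e^{\tau\phi_2}\Delta(\vartheta u)\|\le C(P+N_0)$ and $\tau^2\|e^{\tau\phi_2}(1-\vartheta)u\|\le CN_0$. By~\eqref{eq:ell}, by~\eqref{eq:free} for $w=\vartheta u$, and by Step~2,
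\[
N_2\lesssim\tau^{1/2}(P+N_0)\lesssim\tau^{1/2}P+\tau^{-1/2}N_2 .
\]
The last term is absorbed if $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:UCP}]
By elliptic regularity, $u$ is locally piecewise $H^2$ and satisfies the transmission conditions. Off $\cS$ we have $|\Delta u|\le C(|u|+|\nabla u|+|f|)$.

Choose a cut-off $\theta$ with bounded derivatives, equal to $1$ on $B_{2R}\setminus B_{r_0/2}$, supported in $B_{3R}\setminus B_{r_0/3}$, and locally constant near $\cS$. This is possible because $B_{r_0}$ does not meet $\cS$, and because the outer transition can be placed along faces of cells. Then $\theta u$ is admissible. We apply Proposition~\ref{prop:carleman} to it. For $\tau\ge R^{C_1}$ with $C_1$ large, the terms $|\theta u|$ and $|\nabla(\theta u)|$ are absorbed, and so
\[
\tau^{3/2}\|e^{\tau\phi_2}\theta u\|\lesssim\|e^{\tau\phi_2}\theta f\|+\big\|e^{\tau\phi_2}(|u|+|\nabla u|)\big\|_{\supp\nabla\theta}.
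\]
We have $\phi_2\ge1/R$ on $B_R$, $\phi_2\le3/(4R)$ outside $B_{2R}$, and $\phi_2\le C$ on $\supp\theta$. Using Caccioppoli's inequality on $B_{3R}$ and enlarging $C_1$, we get
\[
\|u\|_{B_R}\le e^{C\tau}\big(\|u\|_{H^1(B_{r_0/2})}+\|f\|_{B_{4R}}\big)+e^{-\tau/(4R)}\|u\|_{B_{4R}} .
\]
Now test the equation with $\theta_0^2u$, where $\theta_0\in C_c^\infty(B_{r_0})$ equals $1$ on $B_{r_0/2}$. Since $E\ge E_0/2>0$, this gives $\|u\|_{B_{r_0/2}}\le C(\|\nabla u\|_{B_{r_0}}+\|f\|_{B_{r_0}})$. The choice $\tau=4sR^{C_1+1}$ yields~\eqref{eq:UCP}.
\end{proof}

Letting $s\to\infty$, we see that a solution of $\cA_\omega u=E_0u$ in $\R^d$ is zero if its gradient vanishes on a ball of radius $r_0$ disjoint from $\cS$.

\section{Initial scale estimate}
\label{sec:ise}

Put $r_*:=\omega_+$ if $E_0$ is a lower band edge, and $r_*:=\omega_-$ otherwise. Write $\cA_*:=\cA_{r_*\be}$ and $a_*:=a_{r_*\be}$, and let $\cA_*(k)$, $k\in\R^d/2\pi\Z^d$, be the Floquet fibres, acting on $k$-quasi-periodic functions. We first show that few Bloch waves have energy close to $E_0$.

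\begin{lemma}\label{lem:floquet}
There exists $\alpha\in(0,1]$ such that, for all $\delta>0$, the set of $k$ with $\dist(E_0,\sigma(\cA_*(k)))\le\delta$ has measure at most $C\delta^\alpha$.
\end{lemma}

\begin{proof}
We claim that $Z:=\{k:E_0\in\sigma(\cA_*(k))\}$ is not the whole torus. Otherwise $E_0$ is an eigenvalue of $\cA_*$ on the cylinder $\R\times(\R/\Z)^{d-1}$. The space $\mathcal E$ of real square-integrable eigenfunctions is invariant under integer translations, and is therefore infinite-dimensional. It is also invariant under the reflections in the hyperplanes $x_1=\pm\frac12$, near which $a_*=1$.

Let $u\in\mathcal E$, and let $u_{\rm e},u_{\rm o}\in\mathcal E$ be its even and odd parts with respect to one of these hyperplanes. Green's formula on the half-cylinder shows that the integral of $u_{\rm e}\partial_1u_{\rm o}-u_{\rm o}\partial_1u_{\rm e}$ over the hyperplane vanishes. On the hyperplane this expression equals $u\,\partial_1u$. Consequently
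\[
\int_{\square_0}a_*|\nabla u|^2=E_0\int_{\square_0}u^2\qquad(u\in\mathcal E).
\]
By Rellich's theorem, the restrictions of elements of $\mathcal E$ to $\square_0$ form a finite-dimensional space. So some non-zero $u\in\mathcal E$ vanishes on $\square_0$. This contradicts Theorem~\ref{thm:UCP} and proves the claim.

Given $k_0$, take a small circle around $E_0$ avoiding $\sigma(\cA_*(k_0))$. By analytic perturbation theory, the product $\Pi(k)$ of the numbers $\lambda_n(r_*,k)-E_0$, taken over the eigenvalues inside the circle, is real-analytic near $k_0$. Its zero set is locally $Z$. Thus the interior of $Z$ is closed, hence empty, and $\Pi\not\equiv0$. By the Weierstrass preparation theorem, the set $\{|\Pi|\le t\}$ has measure $O(t^{\alpha})$ in a neighbourhood of $k_0$, for some $\alpha>0$. For small $\delta$, the condition in the lemma implies $|\Pi(k)|\le C\delta$ there. Compactness of the torus completes the proof.
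\end{proof}

We shall use the matrix Chernoff inequality in the following form~\cite[Theorem~1.1 and Remark~5.3]{Tr}. If $Y_z$ are finitely many independent positive semidefinite $n\times n$ matrices with $\|Y_z\|\le\beta$ and $\sum_z\E Y_z\ge\lambda>0$, then
\begin{equation}\label{eq:chernoff}
\PP\Big[\lambda_1\Big(\sum_zY_z\Big)\le\lambda/2\Big]\le n\,e^{-\lambda/(8\beta)} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ISE}]
Let $\bar r:=(\omega_-+\omega_+)/2$ and
\[
w_z[u]:=\int_{\square_z}|b_{\bar r}-b_{r_*}|(x-z)\,|\nabla u|^2\,dx .
\]
Let $\xi_z$ be the indicator of the event that $\bar r$ lies between $\omega_z$ and $r_*$. The $\xi_z$ are independent and have the same positive mean.

\emph{Step 1: Bloch waves.} Let $v$ belong to the spectral subspace of some $\cA_*(k)$ for $[E_0-\delta_0,E_0+\delta_0]$. If $\delta_0$ is small, then
\begin{equation}\label{eq:bloch}
c\|v\|_{\square_0}^2\le w_0[v]\le C\|v\|_{\square_0}^2 .
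\end{equation}
The upper bound is clear. If the lower bound failed, there would be quasi-periodic functions $v_j$ with $\|v_j\|_{\square_0}=1$, $\|(\cA_*-E_0)v_j\|_{\square_0}\to0$ and $w_0[v_j]\to0$. A subsequence would converge weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to a non-zero solution of $\cA_*v=E_0v$ with $w_0[v]=0$. This is impossible by~\eqref{eq:ball} and Theorem~\ref{thm:UCP}.

\emph{Step 2: random sampling.} Let $\mathcal V$ be the spectral subspace of $\cA_{*,\Lambda}$ for $[E_0-\delta,E_0+\delta]$. Its dimension is at most $CL^d$. The odd extension of $u\in\mathcal V$ is a sum $\sum_{k\in\mathcal K}u_k$ of functions as in Step~1. Here $\mathcal K$ consists of those $k\in\frac\pi L\Z^d/2\pi\Z^d$ for which $\dist(E_0,\sigma(\cA_*(k)))\le\delta$. Lemma~\ref{lem:floquet}, Lipschitz continuity in $k$ and $\delta\ge1/L$ give $\#\mathcal K\le CL^d\delta^\alpha$. By Parseval's identity,
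\[
\|u\|^2_\Lambda=L^d\sum_k\|u_k\|^2_{\square_0},\qquad\sum_{z\in\Lambda}w_z[u]=L^d\sum_kw_0[u_k],
\]
while $w_z[u]\le\#\mathcal K\sum_kw_0[u_k]$ by the Cauchy--Schwarz inequality. So~\eqref{eq:bloch} gives $\sum_zw_z\ge c$ and $w_z\le C\delta^\alpha$ as forms on $\mathcal V$. By~\eqref{eq:chernoff}, we have $\sum_z\xi_zw_z\ge c$ on $\mathcal V$ with probability at least $1-CL^d\exp(-c\delta^{-\alpha})$. If $\delta_0$ is small, then on this event
\begin{equation}\label{eq:sample}
w:=\sum_{z\in\Lambda\setminus\{z_0\}}\xi_zw_z\ge c\quad\text{on $\mathcal V$, for every }z_0\in\Lambda .
\end{equation}

\emph{Step 3: eigenvalue lifting.} Let $a$ be $a_\omega$, possibly modified in $\square_{z_0}$ as in the statement. Let $\mathfrak q[u]:=\int_\Lambda a|\nabla u|^2-E_0\|u\|^2$, and define $\mathfrak q_*$ likewise. Below, the upper sign refers to a lower band edge and the lower sign to an upper band edge. By monotonicity, $\pm\mathfrak q\ge\pm\mathfrak q_*+tw$ for all $t\in[0,1]$.

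Let $\mathcal H\subset H_0^1(\Lambda)$ be the spectral subspace of $\cA_{*,\Lambda}$ for $\{\lambda:\pm(\lambda-E_0)\ge0\}$. By Lemma~\ref{lem:gaps}(b) it contains $\mathcal V$, provided $\delta_0$ is less than the length $g$ of the gap of $\Sigma^*$ adjacent to $E_0$. Write $u\in\mathcal H$ as $u_0+u_1$ with $u_0\in\mathcal V$ and $u_1\perp\mathcal V$. Then $\pm\mathfrak q_*[u]\ge c\delta\|u_1\|_{H^1}^2$, and~\eqref{eq:sample} gives
\[
w[u]\ge\tfrac12w[u_0]-w[u_1]\ge c\|u_0\|^2-C\|u_1\|_{H^1}^2 .
\]
Taking for $t$ a small multiple of $\delta$, we find $\pm\mathfrak q[u]\ge c\delta\|u\|^2$ on $\mathcal H$.

Let $\lambda_n$ be the Dirichlet eigenvalues for the coefficient $a$. By the min-max principle, $\pm(\lambda_n-E_0)\ge c\delta$ for all $n$ such that $\pm(\lambda_n(\cA_{*,\Lambda})-E_0)\ge0$. For the other indices, $\lambda_n$ and $\lambda_n(\cA_{*,\Lambda})$ lie in the same component of $\Sigma^*$ by Lemma~\ref{lem:gaps}(b), so that $|\lambda_n-E_0|\ge g$.
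\end{proof}

\section{Wegner estimate}
\label{sec:wegner}

Since $\mu$ may have atoms, the Wegner estimate has to be proved inside the induction on scales. In this section we show that decay of resolvents up to scale $9\ell$ implies a Wegner estimate at much larger scales.

\subsection{Standard estimates}

Let $\cA=-\operatorname{div}a\nabla$ with $a$ measurable and $\epsilon^2\le a\le1$. Let $\Lambda$ be a cube or $\R^d$, let $E\in[E_0/2,2E_0]$, and put $G_\Lambda=G_\Lambda(E):=(\cA_\Lambda-E)^{-1}$. We freely use Caccioppoli's inequality and the bound $\|G_\Lambda\|_{H^{-1}\to H^1_0}\le C(1+\|G_\Lambda\|)$. We also need three standard facts.

First, Nash's bound on the heat kernel~\cite{Da} gives
\begin{equation}\label{eq:HS}
\|\chi_x\mathbf 1_{[0,2E_0]}(\cA_\Lambda)\|_{\rm HS}\le C .
\end{equation}

Second, if $\dist(E,\sigma(\cA_\Lambda))\ge\delta$ with $0<\delta\le1$, one has the Combes--Thomas estimate
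\begin{equation}\label{eq:CT}
\|\chi_xG_\Lambda\chi_y\|\le C\delta^{-1}e^{-c\delta|x-y|}.
\end{equation}
Indeed, conjugation by an exponential weight of rate $c\delta$ changes $\cA_\Lambda\colon H_0^1\to H^{-1}$ by $O(c\delta)$.

Third, for a cube $Q\subset\Lambda$, let $\partial Q$ denote the set of sites of $Q$ within distance $3$ of $\Lambda\setminus Q$. If $u\in H_0^1(\Lambda)$ solves $(\cA-E)u=f$ in $Q$, and $x\in Q\setminus\partial Q$, then
\begin{equation}\label{eq:GRI}
\|\chi_xu\|\le C(1+\|G_Q\|)\|f\|_Q+C\sum_{\substack{x',x''\in\partial Q\\|x'-x''|\le1}}\|\chi_{x''}G_Q\chi_x\|\,\|\chi_{x'}u\| .
\end{equation}
To see this, take real functions, let $v=G_Q\chi_xg$, and let $\theta$ be a Lipschitz cut-off which passes from $0$ to $1$ in the cells at distance $2$ from $\Lambda\setminus Q$. Then
\begin{equation}\label{eq:green}
\langle\chi_xg,u\rangle=\langle\theta v,f\rangle+\int a\nabla\theta\cdot(u\nabla v-v\nabla u),
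\end{equation}
and Caccioppoli's inequality removes the gradients.

\subsection{Good cubes and safe sites}

With $K$ and $\alpha$ from Theorems~\ref{thm:UCP} and~\ref{thm:ISE}, set
\[
p:=(14K+15d+3)(K+3),\qquad q:=2p+6,\qquad\zeta_0:=\frac{\alpha}{10q}.
\]
The initial scale $\ell_0\in\N$ is chosen last. Every inequality below is asserted for $\ell\ge\ell_0$, with $\ell_0$ sufficiently large in terms of $d,\epsilon,h,\mu,E_0$. Put
\[
I:=[E_0-\ell_0^{-1/4},E_0+\ell_0^{-1/4}],\qquad m_L:=\ell_0^{-1/4}+L^{-1/4}.
\]
As in~\cite{DS}, a single inequality encodes both the size and the decay of the resolvent.

\begin{definition}
Fix $E\in I$. A cube $Q$ is \emph{$(m,t)$-regular} if $E\notin\sigma(\cA_Q)$ and $\|\chi_xG_Q\chi_y\|\le e^{t-m|x-y|}$ for all sites $x,y\in Q$. A cube of side $L$ is \emph{good} if it is $(m_L,\sqrt L)$-regular, and \emph{bad} otherwise. Given a scale $\ell$, a site $x\in\Lambda$ is \emph{safe} if it lies in an $(m_{9\ell},7\sqrt\ell)$-regular cube $Q\subset\Lambda$ of side at most $9\ell$ with $\dist(x,\Lambda\setminus Q)\ge\ell/3$.
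\end{definition}

The statement to be proved by induction is
\[
\mathbf P(L):\qquad\text{for every $E\in I$, a cube of side $L$ is bad with probability at most }\exp(-L^{\zeta_0}).
\]
Given $\ell$, we write $m':=m_{\ell^2}$. Note that $\ell^{-1/4}\le m'\le1/9$.

\begin{lemma}\label{lem:safe}
Let $|E'-E|\le e^{-\ell}$ and $u\in H_0^1(\Lambda)$.
\begin{enumerate}[(a)]
\item If $x$ is safe, with cube $Q$, and $(\cA-E')u=f$ in $Q$, then
\[
\|\chi_xu\|\le\tfrac12\max_{x'\in Q}e^{-m'|x-x'|}\|\chi_{x'}u\|+e^{\ell/2}\|f\|_Q .
\]
\item Suppose that all sites outside a non-empty set $Y\subset\Lambda$ are safe, and that $(\cA-E')u=f$ in $\Lambda\setminus Y$. Then, for $x\notin Y$,
\[
\|\chi_xu\|\le e^{\ell-m'\dist(x,Y)}\sup_{x'\notin Y}\|\chi_{x'}u\|+2e^{\ell/2}\|f\|_{\Lambda\setminus Y}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $e^{-\ell}(9\ell)^de^{7\sqrt\ell}\le\frac12$, the Neumann series shows that $G_Q(E')$ obeys the regularity bound up to a factor $2$. Insert this into~\eqref{eq:GRI}. As $m_{9\ell}-m'\ge\ell^{-1/3}$ and $|x-x'|\ge\ell/3-3$ for $x'\in\partial Q$, we get (a). For (b), iterate (a) as long as the current site is at distance greater than $9\ell$ from $Y$.
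\end{proof}

For a cube $\Lambda$ of side at least $\ell$ and a site $x\in\Lambda$, fix a cube $Q(x)\subset\Lambda$ of side $\ell$ containing $x$, with $\dist(x,\Lambda\setminus Q(x))\ge\ell/3$. If $Q(x)$ is good, then $x$ is safe. Suppose that $\mathbf P(\ell)$ holds and that $\Lambda$ has side at most $\ell^q$. The probability that $\Lambda$ contains $\ell$ disjoint bad cubes of side $\ell$ is at most $(\ell^{qd}\exp(-\ell^{\zeta_0}))^\ell\le e^{-2\ell}$. Hence
\begin{equation}\label{eq:few}
\PP\big[\{x:Q(x)\text{ is bad}\}\text{ can be covered by $\ell$ cubes of side }3\ell\big]\ge1-e^{-2\ell}.
\end{equation}

Call a site $z$ \emph{flexible} if $Q_{4\ell}(z)$ is $(m_{9\ell},7\sqrt\ell)$-regular whenever the profile in $\square_z$ is replaced by $(1-t)b_r+tb_{r'}$, with $t\in[0,1]$ and $r,r'\in[\omega_-,\omega_+]$. This event depends only on the radii in $Q_{4\ell}(z)\setminus\{z\}$.

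\begin{lemma}\label{lem:flex}
If $\mathbf P(L)$ holds for $\ell_0\le L\le9\ell$, then each site is flexible with probability at least $1/2$.
\end{lemma}

\begin{proof}
With probability at least $1/2$, the cubes $Q_j(z)$, $\ell_0\le j\le4\ell$, are all good, and $Q_{\ell_0}(z)$ satisfies the conclusion of Theorem~\ref{thm:ISE} with $\delta=\ell_0^{-1/5}$. We show that $z$ is then flexible.

Let $Z:=\chi_z\nabla$. Changing the profile adds $Z^*WZ$ to the operator, where $W$ is a function with $|W|\le1$. Let $G_j$ and $G_j'$ be the resolvents on $Q_j(z)$ before and after the change, and put $T_j:=ZG_jZ^*$. The resolvent $G_j'$ exists if and only if $1+WT_j$ is invertible, and then
\begin{equation}\label{eq:krein}
(1+WT_j)^{-1}=1-WZG_j'Z^*,\qquad G_j'=G_j-G_jZ^*(1+WT_j)^{-1}WZG_j .
\end{equation}
By Theorem~\ref{thm:ISE}, $\|(1+WT_{\ell_0})^{-1}\|\le C\ell_0^{1/5}\le\ell_0/2$. By Caccioppoli's inequality,
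\begin{equation}\label{eq:ZG}
\|\chi_xG_jZ^*\|=\|ZG_j\chi_x\|\le C\exp\big(\sqrt{2j+1}-m_{2j+1}|x-z|\big).
\end{equation}
For $v=G_jZ^*g$ and $u=G_{j+1}Z^*g'$, the computation leading to~\eqref{eq:green} gives
\[
\langle g,(T_{j+1}-T_j)g'\rangle=\int a\nabla\theta\cdot(u\nabla v-v\nabla u),
\]
with $\nabla\theta$ supported in the cells at distance $j-1$ from $z$. All the rates $m_L$ are at least $\ell_0^{-1/4}\ge j^{-1/4}$, so~\eqref{eq:ZG} yields $\|T_{j+1}-T_j\|\le e^{-\sqrt j}$. These bounds sum to less than $1/\ell_0$. Thus $\|(1+WT_{4\ell})^{-1}\|\le\ell_0$. Now~\eqref{eq:krein} and~\eqref{eq:ZG} give $\|\chi_xG'_{4\ell}\chi_y\|\le C\ell_0\exp(6\sqrt\ell-m_{9\ell}|x-y|)$, which suffices.
\end{proof}

\subsection{Removing resonances shell by shell}

\begin{proposition}\label{prop:W}
Suppose that $\mathbf P(L)$ holds for $\ell_0\le L\le9\ell$. Then, for every $E\in I$ and every cube $\Lambda$ with side in $[\ell^p,\ell^q]$,
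\[
\PP\big[\dist(E,\sigma(\cA_{\omega,\Lambda}))<\exp(-\ell^p)\big]\le e^{-\ell}.
\]
\end{proposition}

\begin{proof}
We work with real functions, and use the parameters
\[
D:=\ell^{14K+10d},\quad J:=\ell^{5d},\quad R:=\ell^3JD,\quad\eta:=\exp(-R^{K+2}),\quad\Theta:=e^{3\ell},\quad\Gamma:=\Theta^7 .
\]
There will be $J$ shells of thickness $D$. Note that $\ell^p=R^{K+3}$, and that $\Lambda$ has at most $\ell^{qd}\le e^{\ell/4}$ sites.

\medskip
\emph{Step 1: free sites.} Consider the sites $z\in\ell^2\Z^d$ with $Q_{4\ell}(z)\subset\Lambda$. At each of them we generate $\omega_z$ as follows (a simple Bernoulli decomposition, cf.~\cite{AGKW}). Draw two independent samples from $\mu$, order them as $r_z\ge r_z'$, and toss a fair coin $\hat\xi_z\in\{0,1\}$. Put $\omega_z=r_z$ if $\hat\xi_z=0$, and $\omega_z=r_z'$ otherwise.

Call such a site \emph{free} if it is flexible and $r_z-r_z'\ge3r_0$. These events are independent, do not involve the coins, and have probability at least $c$ by Lemma~\ref{lem:flex}. Each site of $\Lambda$ has at least $(\ell/2)^d\ge\ell^2/4$ candidates within distance $\ell^3$.

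Let $X$ be the set of free sites. Let $\cB$ be the set of $x\in\Lambda$ such that $\dist(x,X)>\ell$ and $Q(x)$ is bad; if there is no such $x$, let $\cB$ consist of one fixed site. Neither set depends on the coins at free sites. By the above and~\eqref{eq:few}, with probability at least $1-2e^{-2\ell}$,
\begin{equation}\label{eq:env}
\#\cB\le\ell(3\ell)^d\qquad\text{and}\qquad\dist(x,X)\le\ell^3\ \text{ for all }x\in\Lambda .
\end{equation}
Put $\rho(x):=\dist(x,\cB)$ and $X_k:=\{z\in X:\rho(z)\ge kD\}$ for $k\ge1$. We condition on everything except the coins in $X_1$, and assume~\eqref{eq:env}. These coins remain independent and fair.

For $z\in X_1$ let $V_z:=(b_{r_z'}-b_{r_z})^{1/2}(\cdot-z)\,\nabla$. For $\xi\in[0,1]^{X_1}$ define, in the sense of forms,
\[
H(\xi):=H(0)+\sum_{z\in X_1}\xi_zV_z^*V_z ,
\]
where $H(0)$ is $\cA_{\omega,\Lambda}$ with all coins in $X_1$ set to zero. Then $\cA_{\omega,\Lambda}=H(\hat\xi)$. For every $\xi\in[0,1]^{X_1}$, \emph{all sites outside $\cB$ are safe for $H(\xi)$}. Indeed, one can use $Q_{4\ell}(z)$ if $x$ is within distance $\ell$ of a free site $z$, and $Q(x)$ otherwise.

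\medskip
\emph{Step 2: reduction to a matrix.} Let $\Pi$ be the spectral projection of $H(0)$ for $[E-e^{-\ell},E+e^{-\ell}]$, let $n$ be its rank, and let $\chi$ be the indicator of $\{\rho\le\ell^2\}$. By~\eqref{eq:HS}, $n\le C\ell^{qd}$. Applying Lemma~\ref{lem:safe}(b) with $Y=\cB$ to each eigenfunction, we get $\|(1-\chi)\Pi\|_{\rm HS}\le e^{-3\ell}$. Using~\eqref{eq:HS} again,
\begin{equation}\label{eq:n}
n\le2\|\chi\Pi\|_{\rm HS}^2\le C\ell^{2d}\,\#\cB\le\ell^{4d},\qquad\text{and hence}\qquad\Gamma^{n+2}\le e^{\sqrt D}.
\end{equation}
Identify $\operatorname{Ran}\Pi$ with $\R^n$ and let $F:=\chi\Pi\colon\R^n\to L^2(\Lambda)$. We claim that
\begin{equation}\label{eq:ref}
\widetilde G(\xi):=(H(\xi)+FF^*-E)^{-1}\quad\text{exists, with}\quad\|\widetilde G(\xi)\|\le e^{2\ell},\qquad\xi\in[0,1]^{X_1}.
\end{equation}
Since $\|(H(0)+\Pi-E)^{-1}\|\le e^\ell$ and $\|FF^*-\Pi\|\le2e^{-3\ell}$, we have $\|\widetilde G(0)\|\le2e^\ell$. Now let $(H(\xi)+FF^*-E)u=f$. Lemma~\ref{lem:safe}(b) with $Y=\{\rho\le\ell^2\}$ gives
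\[
\|u\|_{\{\rho\ge2\ell^2\}}\le e^{-2\ell}\|u\|+e^{3\ell/4}\|f\| .
\]
Let $\theta$ be a Lipschitz cut-off equal to $1$ on $\{\rho\le3\ell^2\}$ and to $0$ on $\{\rho\ge3\ell^2+2\}$. Its support avoids $X_1$, so $(H(0)+FF^*-E)\theta u=\theta f+[H(0),\theta]u$. Estimating the commutator in $H^{-1}$ by Caccioppoli's inequality, we find
\[
\|\theta u\|\le Ce^\ell\big(\|u\|_{\{\rho\ge2\ell^2\}}+\|f\|\big).
\]
The last two inequalities give $\|u\|\le e^{2\ell}\|f\|$, which proves~\eqref{eq:ref}.

Define the symmetric $n\times n$ matrix $M(\xi):=1-F^*\widetilde G(\xi)F$. Call $\xi$ \emph{resonant} if $M(\xi)$ has an eigenvalue in $[-\eta,\eta]$. If $\xi$ is not resonant, then
\[
(H(\xi)-E)^{-1}=\widetilde G+\widetilde GFM^{-1}F^*\widetilde G
\]
has norm at most $2e^{4\ell}/\eta\le\exp(\ell^p)$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
\PP[\hat\xi\text{ is resonant}]\le e^{-2\ell}.
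\end{equation}

\medskip
\emph{Step 3: dependence on the coins.} By~\eqref{eq:ref}, the block operator $T(\xi)$ with entries $T_{zz'}(\xi):=V_z\widetilde G(\xi)V_{z'}^*$ satisfies $1+\|T(\xi)\|\le\Theta$. For $z\neq z'$ in $X_1$, put $t:=\min(|z-z'|,D/2)\ge\ell^2$. Lemma~\ref{lem:safe}(b) with $Y=\{\rho\le\ell^2\}\cup\{z'\}$ gives
\begin{equation}\label{eq:T}
\|T_{zz'}(\xi)\|\le e^{4\ell-m't}\le\exp(-t^{3/4}).
\end{equation}
For $v\in\R^n$ let $u_v^\xi:=\widetilde G(\xi)Fv$. The resolvent identity yields
\begin{align}
V_zu_v^\xi&=V_zu_v^{\xi'}-\sum_{z'}(\xi-\xi')_{z'}T_{zz'}(\xi)V_{z'}u_v^{\xi'},\label{eq:resa}\\
\langle v',(M(\xi)-M(\xi'))v\rangle&=\sum_z(\xi-\xi')_z\langle V_zu_{v'}^\xi,V_zu_v^{\xi'}\rangle .\label{eq:resb}
\end{align}
We measure the influence of the sites of $X_k$ by the Hilbert norms
\[
\|v\|_{k,\xi}^2:=\sum_{z\in X_k}\|V_zu_v^\xi\|^2+\eta|v|^2 ,
\]
which are non-increasing in $k$. Their dual norms are denoted by $\|\cdot\|_{k,\xi}^*$. If $\xi=\xi'$ outside $X_k$, then~\eqref{eq:resa} and~\eqref{eq:resb} imply
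\begin{equation}\label{eq:compare}
\|v\|_{k,\xi}\le\Theta\|v\|_{k,\xi'},\qquad\|(M(\xi)-M(\xi'))v\|_{k,\xi}^*\le\|v\|_{k,\xi'} .
\end{equation}

Let $\mathcal F_k$ be generated by the coins in $X_1\setminus X_k$. Call $\xi\in[0,1]^{X_1}$ \emph{$k$-compatible} if $\xi=\hat\xi$ outside $X_k$. Call $k\in\{1,\dots,J\}$ \emph{active} if some $k$-compatible $\xi^*\in\{0,1\}^{X_1}$ is resonant. This is an $\mathcal F_k$-measurable event. If $\hat\xi$ is resonant, then all $k$ are active.

\medskip
\emph{Step 4: one site outweighs all later shells.} Let $k$ be active. We claim that there are $v\in\R^n$ and $z_0\in X_k$, both $\mathcal F_k$-measurable, such that for all $k$-compatible $\xi$
\begin{equation}\label{eq:key}
\|v\|_{k,\xi}\le\Theta,\qquad\|M(\xi)v\|^*_{k,\xi}\le2,\qquad\|v\|_{k+1,\xi}\le e^{-\sqrt D},\qquad\|V_{z_0}u_v^\xi\|\ge\Theta^{-2}.
\end{equation}

Let $\xi^*$ be the first resonant $k$-compatible element of $\{0,1\}^{X_1}$ in some fixed order. Choose $v$ with $|v|=1$ and $|M(\xi^*)v|\le\eta$; it will be rescaled at the end. Put
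\[
u:=u_v^{\xi^*},\qquad w:=\Big(\sum_{z\in X_k}\|V_zu\|^2\Big)^{1/2}.
\]
Then $(H(\xi^*)-E)u=FM(\xi^*)v$. This right-hand side has norm at most $\eta$ and is supported in $\{\rho\le\ell^2\}$. From $F^*u=v-M(\xi^*)v$ and~\eqref{eq:ref} we get $\frac12\le\|u\|\le e^{2\ell}$. The coefficient of $H(\xi^*)$ is of the form~\eqref{eq:coef}, so Theorem~\ref{thm:UCP} applies to the odd extension of $u$. By~\eqref{eq:ball}, the cell of each $z\in X_k$ contains a ball $B_{r_0}(x_z)$, disjoint from the jump set, with $\|\nabla u\|_{B_{r_0}(x_z)}\le Cw$.

\emph{A lower bound on $w$.} Pick $x\in\Lambda$ with $\|\chi_xu\|\ge e^{-\ell}$. At least $(R/4d)^d$ sites of $\Lambda$ lie within distance $R/4d$ of $x$. At most $\#\cB\,(4JD)^d<(R/4d)^d$ sites have $\rho<2JD$. By~\eqref{eq:env} there is thus a site $z\in X_k$ with $\square_x\subset B_R(x_z)$. The ball $B_{4R}(x_z)$ meets a bounded number of reflected copies of $\Lambda$. So~\eqref{eq:UCP} with $s=4\ell$ gives $e^{-\ell}\le C\exp(4\ell R^K)(w+\eta)+Ce^{-2\ell}$. It follows that
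\begin{equation}\label{eq:wlow}
w\ge\eta^{1/4},\qquad\eta^{1/2}\le e^{-D}w,\qquad w\le\|v\|_{k,\xi^*}\le2w .
\end{equation}

\emph{A bound on the tail of $u$ in terms of $w$.} Put $\mathfrak m(t):=\max\{\|\chi_xu\|:x\in\Lambda,\ \rho(x)\ge t\}$, $R':=2d\ell^3$ and $N:=(R')^K$. Let $t\ge kD$ and $\rho(x)\ge t+5R'$. A free site $z$ within distance $\ell^3$ of $x$ belongs to $X_k$, and $\square_x\subset B_{R'}(x_z)$. Folding $\R^d$ back onto $\Lambda$ does not increase distances, so $B_{4R'}(x_z)$ only meets cells with $\rho\ge t$ and their mirror images. Hence~\eqref{eq:UCP} gives
\[
\mathfrak m(t+5R')\le Ce^{sN}w+C(R')^de^{-s}\,\mathfrak m(t)\qquad(s\ge1).
\]
Set $g_j:=\log^+(\mathfrak m(kD+5jR')/w)$ and take $s=1+g_j/(2N)$. We obtain
\[
g_{j+1}\le\Big(1-\frac1{2N}\Big)g_j+2N,\qquad\text{hence}\qquad g_j\le e^{-j/(2N)}g_0+4N^2 .
\]
By~\eqref{eq:wlow}, $g_0\le2\ell+R^{K+2}\le e^\ell$. For $j=2N\ell$ we get $g_j\le5N^2\le\sqrt D$, while $5jR'\le D/4$. Therefore $\mathfrak m(kD+D/4)\le e^{\sqrt D}w$. Lemma~\ref{lem:safe}(b) with $Y=\{\rho<kD+D/4\}$ and Caccioppoli's inequality now give
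\begin{equation}\label{eq:tail}
\|V_zu\|\le\exp(-D^{3/4})\,w\qquad\text{for all }z\in X_k\text{ with }\rho(z)\ge kD+D/2 .
\end{equation}

\emph{Passing from $\xi^*$ to $\xi$.} Let $\xi$ be $k$-compatible and $z\in X_{k+1}$. Every $z'\in X_k$ either satisfies~\eqref{eq:tail} or has $|z-z'|\ge D/2$. So~\eqref{eq:resa} with $\xi'=\xi^*$, together with~\eqref{eq:T}, gives $\|V_zu_v^\xi\|\le e^{\ell}\Theta\exp(-(D/2)^{3/4})w$. With~\eqref{eq:wlow} this shows that
\[
\|v\|_{k+1,\xi}\le e^{-\sqrt D}w .
\]
Choose $z_0\in X_k$ with $\|V_{z_0}u\|\ge e^{-\ell}w$. We use~\eqref{eq:resa} with the roles of $\xi$ and $\xi^*$ exchanged, and then~\eqref{eq:T} and~\eqref{eq:compare}, to get
\[
e^{-\ell}w\le\Theta\|V_{z_0}u_v^\xi\|+e^{\ell}\exp(-\ell^{3/2})\cdot2\Theta w .
\]
Hence $\|V_{z_0}u_v^\xi\|\ge2\Theta^{-2}w$.

Finally, rescale $v$ so that $\|v\|_{k,\xi^*}=1$. In view of~\eqref{eq:wlow}, we have just proved the last two bounds in~\eqref{eq:key}. The first two follow from~\eqref{eq:compare}, because $\|M(\xi^*)v\|_{k,\xi}^*\le\eta^{1/2}|v|\le1$.

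\medskip
\emph{Step 5: counting resonances.} Let $s_1(k,\xi)\le\dots\le s_n(k,\xi)$ be the singular values of $M(\xi)$ as a map from $(\R^n,\|\cdot\|_{k,\xi})$ to $(\R^n,\|\cdot\|^*_{k,\xi})$, and put $s_0:=0$. They are non-decreasing in $k$ by the min-max principle. Define
\[
\nu_k:=\max\big\{j\in\{0,\dots,n\}:\ s_j(k,\xi)\le\Gamma^j\text{ for some $k$-compatible }\xi\big\}.
\]
Then $\nu_k$ is $\mathcal F_k$-measurable and $\nu_{k+1}\le\nu_k$. We claim that
\begin{equation}\label{eq:drop}
\PP[\nu_{k+1}=\nu_k\mid\mathcal F_k]\le\tfrac12\qquad\text{whenever $k$ is active.}
\end{equation}

Take $v$ and $z_0$ from Step~4 and put $\Phi(\xi):=\langle v,M(\xi)v\rangle$. Suppose that $\nu_{k+1}=\nu_k=:\nu$. Choose a $(k+1)$-compatible $\xi$ with $s_\nu(k+1,\xi)\le\Gamma^\nu$, and drop it from the notation for the moment. There is a subspace $U_1$ of dimension $\nu$ such that
\[
\|Mv_1\|_k^*\le\|Mv_1\|_{k+1}^*\le\Gamma^\nu\|v_1\|_{k+1}\le\Gamma^\nu\|v_1\|_k\qquad(v_1\in U_1).
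\]
Since $\xi$ is also $k$-compatible and $\nu_k=\nu$, there is a subspace $U_2$ of dimension $n-\nu$ such that
\[
\|Mv_2\|_k^*\ge\Gamma^{\nu+1}\|v_2\|_k\qquad(v_2\in U_2).
\]
These subspaces intersect trivially, so we can write $v=v_1+v_2$ with $v_i\in U_i$. By~\eqref{eq:key},
\[
\Gamma^{\nu+1}\|v_2\|_k\le\|Mv\|_k^*+\|Mv_1\|_k^*\le2+\Gamma^\nu(\Theta+\|v_2\|_k).
\]
Thus $\|v_2\|_k\le2\Theta/\Gamma$ and $\|v_1\|_k\le2\Theta$. Using~\eqref{eq:key} and~\eqref{eq:n}, we get
\[
|\Phi(\xi)|\le\|v\|_{k+1}\|Mv_1\|_{k+1}^*+\|Mv\|_k^*\|v_2\|_k\le2\Theta\Gamma^ne^{-\sqrt D}+4\Theta/\Gamma\le5\Theta^{-6}.
\]
As $\hat\xi=\xi$ outside $X_{k+1}$, \eqref{eq:compare} and~\eqref{eq:key} give $|\Phi(\hat\xi)-\Phi(\xi)|\le e^{-2\sqrt D}$. We have shown that
\[
\nu_{k+1}=\nu_k\quad\Longrightarrow\quad|\Phi(\hat\xi)|\le\Theta^{-5}.
\]
On the other hand, \eqref{eq:resb} and~\eqref{eq:key} give $\partial\Phi/\partial\xi_{z_0}=\|V_{z_0}u_v^\xi\|^2\ge\Theta^{-4}$ at every $k$-compatible $\xi$. So, whatever the other coins in $X_k$ are, at most one value of $\hat\xi_{z_0}$ gives $|\Phi(\hat\xi)|\le\Theta^{-5}$. Since $v$ and $z_0$ are $\mathcal F_k$-measurable, this proves~\eqref{eq:drop}.

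By~\eqref{eq:drop}, $\E[2^{\nu_{k+1}}\mid\mathcal F_k]\le\frac34\,2^{\nu_k}$ whenever $k$ is active. Iterating, and using $0\le\nu_k\le n\le\ell^{4d}$, we obtain
\[
\PP[1,\dots,J\text{ are all active}]\le2^n(3/4)^J\le e^{-2\ell}.
\]
This proves~\eqref{eq:goal}. The total exceptional probability is at most $3e^{-2\ell}\le e^{-\ell}$.
\end{proof}

\section{Multiscale analysis}
\label{sec:msa}

The deterministic part of the induction follows the pattern introduced by Fr\"ohlich and Spencer~\cite{FS}.

\begin{theorem}\label{thm:MSA}
$\mathbf P(L)$ holds for all $L\ge\ell_0$.
\end{theorem}

\begin{proof}
Let first $\ell_0\le L\le\ell_0^q$. Apply Theorem~\ref{thm:ISE} with $\delta=\ell_0^{-1/5}$, and then~\eqref{eq:CT}. As $m_L\le2\ell_0^{-1/4}$, a cube of side $L$ is good outside an event of probability at most $C\ell_0^{qd}\exp(-c\ell_0^{\alpha/5})\le\exp(-L^{\zeta_0})$.

Now let $L>\ell_0^q$, and assume the claim for all scales in $[\ell_0,L)$. Put $\ell:=\lceil L^{1/q}\rceil$ and $L_1:=\ell^{p+1}$, and let $\Lambda$ have side $L$. By~\eqref{eq:few} and Proposition~\ref{prop:W}, the following hold outside an event of probability at most $e^{-2\ell}+L^{d+1}e^{-\ell}\le\exp(-L^{\zeta_0})$:
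\begin{itemize}
\item the unsafe sites of $\Lambda$ are covered by $\ell$ cubes of side $3\ell$;
\item $\|G_Q\|\le\exp(\ell^p)$ for every cube $Q\subset\Lambda$ of side at least $\ell^p$.
\end{itemize}
We show that $\Lambda$ is then good.

Enclose the $L_1$-neighbourhood in $\Lambda$ of each covering cube in a subcube of $\Lambda$ of side $3L_1$. As long as two subcubes share a site, replace them by a subcube containing both, whose side is the sum of their sides. We end with at most $\ell$ disjoint cubes $Q^i\subset\Lambda$, whose sides add up to at most $3\ell L_1$. Each unsafe site lies in some $Q^i$ together with its $L_1$-neighbourhood in $\Lambda$. In particular, every $\partial Q^i$ is at distance at least $L_1-3$ from all unsafe sites.

Fix $y\in\Lambda$ and $f$ with $\|f\|=1$, and put $g(x):=\|\chi_xG_\Lambda\chi_yf\|\le\exp(\ell^p)$. Let $x_i$ maximise $g$ on $\partial Q^i$. Starting from a site with $g>0$, we move as follows until we are within distance $3\ell L_1$ of $y$.
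\begin{itemize}
\item From a safe site $x$ we \emph{step} to a site $x'$ with $g(x)\le\frac12e^{-m'|x-x'|}g(x')$. It exists by Lemma~\ref{lem:safe}(a).
\item From an unsafe site $x\in Q^i$ we \emph{jump} to $x_i$. By~\eqref{eq:GRI}, $g(x)\le\exp(2\ell^p)g(x_i)$.
\end{itemize}
The steps between two consecutive jumps have total length at least $L_1-3$, and $m'(L_1-3)>2\ell^p$. So $g$ increases strictly from one landing point to the next, and there are at most $\ell$ jumps. Each step at least doubles $g$, so the process terminates. If it starts at $x$, its steps have total length at least $|x-y|-6\ell L_1$. Hence
\[
g(x)\le\exp\big(\ell^p+2\ell^{p+1}+6\ell L_1-m'|x-y|\big)\le\exp\big(\sqrt L-m_L|x-y|\big),
\]
because $\sqrt L\ge\ell^{p+3}/2$ and $m'\ge m_L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:W}]
By Theorem~\ref{thm:MSA}, with probability at least $1-L^d\exp(-\ell^{\zeta_0})$ all subcubes of side $\ell$ are good, so that all sites are safe. Let $u\in H_0^1(\Lambda)$ solve $\cA_\omega u=E'u$ with $|E'-E|\le e^{-\ell}$. Lemma~\ref{lem:safe}(a), applied at a site where $\|\chi_xu\|$ is maximal, shows that $u=0$.
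\end{proof}

It remains to pass from a fixed energy to an interval of energies. For related arguments see~\cite{ETV,Ch} and the spectral reductions in~\cite{BK,GK}. Let $I_0$ be the closed interval concentric with $I$ and of half its length. For large $j\in\N$ put
\[
\ell(j):=\lfloor j^{\zeta_0}/10\rfloor,\qquad\eta_j:=\tfrac12e^{-\ell(j)},\qquad\cR_{x,j}:=\{E:\dist(E,\sigma(\cA_{\omega,Q_j(x)}))\le\eta_j\}.
\]

\begin{lemma}\label{lem:conc}
For large $j$ and every $x\in\Z^d$, we have $\|\chi_x\mathbf 1_{I_0\setminus\cR_{x,j}}(\cA_\omega)\|^2\le C\eta_j$ with probability at least $1-\eta_j$.
\end{lemma}

\begin{proof}
Partition $I_0$ into at most $\eta_j^{-3}$ intervals $I^i$ of length at most $\eta_j^3$, and pick $E^i\in I^i$. By Theorem~\ref{thm:MSA}, $Q_j(x)$ is good at all the energies $E^i$ with probability at least $1-\eta_j^{-3}\exp(-j^{\zeta_0})\ge1-\eta_j$.

If $I^i\not\subset\cR_{x,j}$, then $\|G_{Q_j(x)}(E^i)\|\le2/\eta_j$. A unit vector $u\in\operatorname{Ran}\mathbf 1_{I^i}(\cA_\omega)$ satisfies $\|(\cA_\omega-E^i)u\|\le\eta_j^3$. So~\eqref{eq:GRI} with $\Lambda=\R^d$ gives
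\[
\|\chi_xu\|\le C\eta_j^2+Cj^d\exp\big(\sqrt{2j+1}-\ell_0^{-1/4}(j-3)\big)\le C\eta_j^2 .
\]
Summing $\|\chi_x\mathbf 1_{I^i}(\cA_\omega)\|^2\le C\eta_j^4$ over these $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DL}]
Let $T_f:=\chi_x\mathbf 1_{I_0}(\cA_\omega)f(\cA_\omega)\chi_y$. By~\eqref{eq:HS} its trace norm is at most $C$, so $\|T_f\|_{\rm HS}^2\le C\|T_f\|\le C$. We may therefore assume that $j:=\lfloor|x-y|/3\rfloor$ is large.

If $\cR_{x,j}\cap\cR_{y,j}\cap I_0\ne\emptyset$, then one of the at most $Cj^d$ eigenvalues of $\cA_{\omega,Q_j(x)}$ in $I$ lies within $e^{-\ell(j)}$ of $\sigma(\cA_{\omega,Q_j(y)})$. The two operators are independent. By Theorem~\ref{thm:W}, this event has probability at most $Cj^{2d}\exp(-\ell(j)^{\zeta_0})$. On its complement, for all $f$,
\[
\|T_f\|\le\|\chi_x\mathbf 1_{I_0\setminus\cR_{x,j}}(\cA_\omega)\|+\|\mathbf 1_{I_0\setminus\cR_{y,j}}(\cA_\omega)\chi_y\| .
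\]
With Lemma~\ref{lem:conc} we obtain
\[
\E\Big[\sup_f\|T_f\|_{\rm HS}^2\Big]\le C\eta_j^{1/2}+Cj^{2d}\exp(-\ell(j)^{\zeta_0}).
\]
This gives the claim with $\zeta=\zeta_0^2/2$. Summation over $x$ yields~\eqref{eq:moments}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AL}]
By~\eqref{eq:moments}, \eqref{eq:HS} and the RAGE theorem, the spectrum in $I_0$ is almost surely pure point.

Consider the event that every cube of side $\ell(j)$ in $Q_{4j}(x)\setminus Q_j(x)$ is good at every eigenvalue of $\cA_{\omega,Q_j(x)}$ in $I$. By independence and Theorem~\ref{thm:MSA}, it fails with probability at most $Cj^{2d}\exp(-\ell(j)^{\zeta_0})$. By the Borel--Cantelli lemma, almost surely, for each $x\in\Z^d$ both this event and the bound of Lemma~\ref{lem:conc} hold for all large $j$.

Let $\psi$ be a normalised eigenfunction with eigenvalue $E'\in I_0$, and choose $x$ with $\chi_x\psi\ne0$. As soon as $C\eta_j<\|\chi_x\psi\|^2$, the bound of Lemma~\ref{lem:conc} forces $E'\in\cR_{x,j}$. So $E'$ lies within $e^{-\ell(j)}$ of an eigenvalue $E\in I$ of $\cA_{\omega,Q_j(x)}$. At the energy $E$ and the scale $\ell(j)$, all sites $y$ with $3j/2\le|y-x|\le3j$ are safe in $\Lambda=\R^d$. Lemma~\ref{lem:safe}(b) gives
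\[
\|\chi_y\psi\|\le\exp\big(\ell(j)-\ell_0^{-1/4}j/2\big)\qquad\text{if }|y-x|\in\{2j,2j+1\}.
\]
As this holds for all large $j$, the theorem follows with $m=\ell_0^{-1/4}/5$.
\end{proof}

\end{document}
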